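# A very general curve of genus at least four does not inject into the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every complex variety of dimension $n$, affine or projective, admits an injective morphism to affine or projective space of dimension $2n+1$. We prove that this bound is optimal for every $n$, and that in the projective case it is optimal even for smooth varieties. The main case is that of curves. For $g\ge4$, the curves of genus $g$ that are birational to a plane curve with only unibranch singularities depend on at most $2g$ moduli. Hence a very general curve of genus $g$ injects into $\mathbb P^2$ if and only if $g\le 3$. Over $\mathbb C$, this proves a conjecture of Ballico and Ventura with the optimal threshold.

## 1. Introduction

We work over $\mathbb C$. *Injective* means injective on points. *Very general* means outside a countable union of proper closed subvarieties.

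Breiding, Gesmundo, Michałek and Vannieuwenhoven [BGMV, Question 9] show that $2n+1$ generic linear measurements identify every point of an $n$-dimensional algebraic model. Can specially designed polynomial measurements always do better? They record as open whether every $n$-dimensional projective variety injects into $\mathbb P^{2n}$, and in particular whether every smooth projective curve injects into $\mathbb P^2$ [BGMV, §3.3 and §7]. The first question is also [Gö, Question 1.1]. The second asks whether every curve is birational to a *cuspidal* plane curve, that is, one whose singularities are all unibranch.

The following was known.

* Piene [Pi] proved that a general canonical curve of genus 4 has no injective linear projection to $\mathbb P^2$. This excludes a single line bundle.
* Görlach [Gö], extending work of Dufresne and Jeffries [DJ], proved that an injection $X\to\mathbb P^s$ given by a proper power of a line bundle has $s\ge 2\dim X$. He also gave varieties that do not inject into $\mathbb P^{2n-1}$.
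* Ballico and Ventura [BV] constructed many injections of special curves. They conjectured that for large $g$ a very general curve of genus $g$ does not inject into $\mathbb P^2$.

To my knowledge, no irreducible variety was known to require $2n+1$ dimensions. For curves, the difficulty is that the genus bounds neither the degree of a cuspidal model nor the complexity of its singularities.

**Theorem A.** *Let $g\ge4$. The smooth projective curves of genus $g$ that admit an injective morphism to $\mathbb P^2$ lie in a countable union of subvarieties of $\mathcal M_g$ of dimension at most $2g$. In particular, since $2g<3g-3$, a very general curve of genus $g$ admits no such morphism.*

The threshold is optimal. Hyperelliptic curves inject through the model $y^2=f(x)$ with $\deg f=2g+1$, and every other curve of genus at most 3 is a smooth plane curve. The bound $2g$ is attained by smooth plane quintics, and hyperelliptic curves give $2g-1$ moduli in every genus.

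**Theorem B.** *Let $S$ be a smooth projective variety of dimension $n\ge2$ with $H^1(\mathcal O_S)=0$ and $h^0(K_S)\ge2$, for example a smooth hypersurface of degree $n+3$ in $\mathbb P^{n+1}$. The blow-up of $S$ at a very general pair of points admits no injective morphism to $\mathbb P^{2n}$.*

**Theorem C.** *For every $n\ge1$ there is an irreducible affine variety of dimension $n$ that admits no injective polynomial map to $\mathbb C^{2n}$.*

So the count $2n+1$ in [BGMV] is optimal among all polynomial measurement maps, of any degree.

**Method.** The complement of a cuspidal curve $\{F=0\}$ of degree $d$ and genus $g$ has Euler characteristic $2g+1$, whatever $d$ is. We show that this number bounds the moduli.

If the cyclic cover $w^d=F$ has no holomorphic 1-forms, we use the connection on the canonical bundle defined by the multivalued volume form $F^{-3/d}\,dx\wedge dy$ (§3). If it has a holomorphic 1-form, that form has constant periods and at most $2g$ varying critical values, and these control the curve (§4).

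Several ingredients are borrowed. The use of $T(-\log D)$ for cuspidal curves follows Flenner and Zaidenberg [FZ]. Lemma 3.2 adapts the theory of barks of Fujita [Fu] and Miyanishi–Tsunoda. Lemma 4.3 is related to Libgober's work on Albanese varieties of cyclic covers [Li]. Section 4.3 is modelled on Arakelov's rigidity theorem for fibrations.

## 2. Preliminaries

We write $e$ for the topological Euler characteristic and $q=h^0(\Omega^1)$.

### 2.1. Quoted results

**(V)** (Kawamata–Viehweg–Miyaoka vanishing; see [Sa].) If $Q$ is a nef and big $\mathbb Q$-divisor on a smooth projective surface, then $H^i(\mathcal O(-\lceil Q\rceil))=0$ for $i<2$.

Let $\mathcal F$ be a foliation with reduced singularities on a smooth projective surface, and put $K_{\mathcal F}=T_{\mathcal F}^*$. Singularities with a first integral $x^ay^b$, $a,b>0$, are reduced. A reduced singularity lies on at most two invariant branches, and these are smooth and transverse. Assume that $\mathcal F$ is not a fibration by rational curves. The next two results are due to Miyaoka, McQuillan, Brunella and Mendes; see [Br, Chapters 5, 7–9] or the summary in [PS, §2].

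**(F1)** There is a birational morphism $\sigma$ onto a smooth surface, with reduced image foliation $\mathcal F_0$, such that $K_{\mathcal F}-\sigma^*K_{\mathcal F_0}$ is effective and $K_{\mathcal F_0}$ is pseudoeffective. In the Zariski decomposition $K_{\mathcal F_0}=P_0+N_0$, the divisor $N_0$ is supported on invariant rational curves, and $\lfloor N_0\rfloor=0$.

**(F2)** If $P_0\not\equiv0$ and $P_0^2=0$, then one of the following holds.

* $\mathcal F_0$ is a Hilbert modular foliation. Then all its invariant algebraic curves are rational (see also [MP]).
* $P_0$ is numerically a positive multiple of the fibre of a fibration. Then $\mathcal F_0$ either equals this fibration or is everywhere transverse to its general fibre.

### 2.2. Cuspidal curves

Let $\bar C=\{F=0\}\subset\mathbb P^2$ be cuspidal, of degree $d$ and geometric genus $g\ge4$. Then $d\ge5$. Let $V\to\mathbb P^2$ be the minimal embedded resolution, $D$ the reduced total transform, and $C\subset D$ the strict transform. Put $U=V\setminus D=\mathbb P^2\setminus\bar C$.

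Since the singularities are unibranch, $D$ is a simple normal crossing divisor whose dual graph is a tree. Every component other than $C$ is rational and meets at most three other components. The surface $U$ is affine. As $\bar C$ is homeomorphic to $C$,
$$e(U)=2g+1.$$

For a connected reduced curve $A$ on a rational surface, adjunction gives $H^0(K+A)\cong H^0(\omega_A)$, so $h^0(K+A)=p_a(A)$. In particular $K_V+C$ is effective.

The surface $\tilde U=\{F=1\}\subset\mathbb C^3$ is a cyclic étale cover of $U$ of degree $d$. For $\ell\mid d$, normalize $V$ in the intermediate cover of degree $\ell$, and let $Y_\ell$ be the minimal resolution. The normalization has only cyclic quotient singularities, which lie over nodes of $D$.

Let $D_Y\subset Y_\ell$ be the preimage of $D$. The cover is totally ramified along $C$, so $D_Y$ contains a copy of $C$ that the Galois group fixes pointwise. The other components of $D_Y$ are contracted by $Y_\ell\to\mathbb P^2$, so their intersection matrix is negative definite.

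### 2.3. Reduction to a family

Let $\Sigma\subset\mathcal M_g$ consist of the double covers of curves and the covers of $\mathbb P^1$ with at most $2g+3$ branch points. Double covers of genus $h$ curves have at most $2g-1-h$ moduli. So, after enlarging $\Sigma$, we may assume that it is a countable union of closed subvarieties of dimension at most $2g$.

By spreading out and Noetherian induction, the integral plane curves of degree $d$ form finitely many smooth strata over which, locally, the pairs $(V,D)$ form a smooth family with a relative normal crossing divisor. Genus and cuspidality are constant on each stratum. It suffices to show that each cuspidal stratum of genus $g$ has image of dimension at most $2g$ in $\mathcal M_g$.

Suppose not. Then there is such a family $(V_t,D_t)$ over a polydisc $B$ with the following property.

> $(\ast)$ For all $t\in B$, the curve $C_t$ is not hyperelliptic, and the Kodaira–Spencer map $T_tB\to H^1(T_{C_t})$ has rank greater than $2g$.

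In particular $C_t\notin\Sigma$ outside a countable union of proper analytic subsets of $B$. The surfaces $Y_{\ell,t}$ also form smooth families, because $(V_t,D_t)$ is a product near each point. To *shrink* the base will mean to pass to a smaller polydisc, possibly with another centre.

We contradict $(\ast)$ in §3 when $q(Y_d)=0$, and in §4 when $q(Y_d)>0$.

## 3. The case $q(Y_d)=0$

Fix a fibre $(V,D)$. Successively contract $(-1)$-curves $E$ with $(K+D)\cdot E\le0$, replacing $D$ by its image, until none remains. Call the result $(V',D')$. Write $K'=K_{V'}$ and $T'=T_{V'}(-\log D')$.

If a contracted curve $E$ lies in the boundary, it meets at most two other components. Otherwise it meets the boundary exactly once, because $U$ contains no complete curve. In both cases the boundary remains a normal crossing tree containing $C$. Its complement either is unchanged or loses a copy of $\mathbb A^1$. Thus
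$$e(V'\setminus D')\le 2g+1. \tag{1}$$

By the stability of $(-1)$-curves [Ko], these contractions extend to nearby fibres. So the Kodaira–Spencer map of the curves $C_t$ factors through $H^1(T')$. We will prove that $h^1(T')\le2g$.

**Lemma 3.1.** *The divisor $K'+D'$ is big, and $H^0(T')=0$.*

*Proof.* The map given by $|K'+C|$ restricts to the canonical embedding of $C$. A rational surface cannot dominate $C$, so the image of this map is a surface. Hence $K'+C$ is big, and so is $K'+D'$.

The flow of a section of $T'$ acts trivially on $C$, hence on $H^0(K'+C)\cong H^0(K_C)$. It therefore preserves the fibres of a generically finite map, and is trivial. ∎

**Lemma 3.2.** *$H^i(-K'-D')=0$ for $i=0,1$.*

*Proof.* A *twig* is a maximal chain $T_1,\dots,T_k$ of rational components of $D'$ in which $T_1$ has valency 1 and the other members have valency 2. Distinct twigs are disjoint.

We have $(K'+D')\cdot T_i\le0$. Bigness therefore excludes $T_i^2\ge0$, and the construction of $V'$ excludes $T_i^2=-1$. So $T_i^2\le-2$, and the twigs are negative definite.

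Let $N$ be the $\mathbb Q$-divisor supported on the twigs such that $P=K'+D'-N$ is orthogonal to all twig components. The coefficient of $T_i$ in $N$ is
$$\delta(T_{i+1},\dots,T_k)/\delta(T_1,\dots,T_k),$$
where $\delta$ is the determinant of minus the intersection matrix and $\delta(\emptyset)=1$. These coefficients lie in $(0,1)$, and that of $T_k$ is at most $1/2$. So $\lceil P\rceil=K'+D'$. If $P$ is nef, then it is the positive part of $K'+D'$, hence big, and (V) proves the lemma.

Clearly $P\cdot C>0$. Let $E\subset D'$ be a rational component in no twig, of valency $a$ and meeting $b$ twigs. Then $P\cdot E\ge a-2-b/2$. One branch at $E$ leads to $C$, so $a-b\ge1$. If $a-b=1$ then $b\ge2$, since otherwise $E$ would lie in a twig. In all cases $P\cdot E\ge0$.

Suppose now that $P\cdot E<0$ for some curve $E\not\subset D'$. Then $K'\cdot E<0$. Also $E^2<0$, since $P=(K'+C)+(D'-C-N)$ is effective. So $E$ is a $(-1)$-curve.

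Let $K'+D'=P_1+N_1$ be the Zariski decomposition. For each twig component $T$ we have $(N_1-N)\cdot T=-P_1\cdot T\le0$. Negative definiteness gives $N_1\ge N$. From $P=P_1+(N_1-N)$ we conclude that $E\subset\operatorname{Supp}N_1$.

Thus $P_1+(N_1+E)$ is the Zariski decomposition of $K'+D'+E$, and
$$g+D'\cdot E-1=h^0(K'+D'+E)=h^0(\lfloor P_1\rfloor)=h^0(K'+D')=g.$$
Hence $(K'+D')\cdot E=0$, contrary to the construction of $V'$. So $P$ is nef. ∎

**Lemma 3.3.** *$h^0(\Omega^1(\log D')\otimes K')\le h^0(2K'+D')$.*

*Proof.* The components of $D_Y=Y_d\setminus\tilde U$ are linearly independent in $H^2(Y_d,\mathbb C)$. Indeed, only $C$ has positive degree over $\mathbb P^2$, and the others have negative definite intersection matrix. The Gysin sequence gives
$$H^1(\tilde U,\mathbb C)=H^1(Y_d,\mathbb C)=0.$$

The form $\omega=x\,dy\wedge dz+y\,dz\wedge dx+z\,dx\wedge dy$ vanishes nowhere on $\tilde U$ and is an eigenvector of the Galois group. On $U$ it is the multivalued form given in the chart $z=1$ by $F^{-3/d}dx\wedge dy$. Its $d$-th tensor power is a rational section of $dK'$ whose divisor is supported on $D'$. Therefore
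$$\nabla\eta=\mathrm d(\eta/\omega)\otimes\omega$$
defines a connection on $K'$ with logarithmic poles along $D'$. It gives a linear map
$$\nabla:H^0(\Omega^1(\log D')\otimes K')\longrightarrow H^0(\Omega^2(\log D')\otimes K')=H^0(2K'+D').$$
We show that this map is injective.

Let $\nabla\eta=0$. The pull-back of $\eta$ to $V$ is regular on all of $U$: at each blow-up, a simple pole along the exceptional curve is cancelled by the zero of the pulled-back 2-form. Thus $\eta/\omega$ is a closed regular 1-form on the affine surface $\tilde U$.

By the algebraic de Rham theorem, $\eta/\omega=\mathrm df$ with $f\in\mathbb C[\tilde U]$. After projecting $f$ to an eigenspace, $h=f\omega$ is Galois invariant. So $h$ is a regular 2-form on $U$ with $\nabla h=\eta$.

At a general point of $C=\{x=0\}$ write $\omega=x^{-3/d}\omega_0$, where $\omega_0$ generates $K_V$. Suppose that $h=x^{-k}h_0\,\omega_0$ with $k\ge1$ and $h_0|_C\ne0$. Then
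$$\eta=x^{-k}\Big(\big(\tfrac3d-k\big)h_0\frac{dx}x+\mathrm dh_0\Big)\otimes\omega_0 .$$
Since $3/d\notin\mathbb Z$, this pole is not logarithmic, a contradiction. So $h$ is a holomorphic 2-form on $\mathbb P^2$. Hence $h=0$ and $\eta=0$. ∎

For the rank two bundle $T'$, Riemann–Roch gives
$$\chi(\mathcal O)-\chi(T')+\chi(\det T')=c_2(T')=e(V'\setminus D').$$
By Lemmas 3.1 and 3.2 and Serre duality, this reads
$$1+h^1(T')-h^0(\Omega^1(\log D')\otimes K')+h^0(2K'+D')=e(V'\setminus D').$$
Lemma 3.3 and (1) now give $h^1(T')\le2g$. This contradicts $(\ast)$.

## 4. The case $q(Y_d)>0$

Let $\ell\mid d$ be minimal with $q(Y_\ell)>0$; then $\ell\ge2$. Write $\rho:Y=Y_\ell\to V$, and let $G$ be the Galois group. Choose a nonzero holomorphic 1-form $\alpha$ on $Y$ with $\gamma^*\alpha=\lambda(\gamma)\alpha$ for a character $\lambda$ of $G$. The character is faithful, since otherwise $\alpha$ would descend to a smaller cover.

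We will use the following fact.

> $(\dagger)$ A holomorphic 1-form $\beta$ on $Y$ that restricts to zero on every component of $D_Y$ is zero.

Indeed, $D_Y$ supports the pull-back of $\bar C$. So $i\beta\wedge\bar\beta$ has integral zero against the pulled-back Fubini–Study form, which forces $\beta=0$.

### 4.1. The zeros of $\alpha$

Call a component $E$ of $D$ *active* if $\alpha$ restricts nontrivially to its strict preimage $E_Y\subset Y$. The curve $C$ is inactive, because $G$ fixes it pointwise. The curves contracted by $\rho$ are rational, so $\alpha$ restricts to zero on them. By $(\dagger)$, the number $r$ of active components is positive.

**Lemma 4.1.** *Let $E$ be active. The cover is unramified along $E$. The curve $E$ meets exactly three other components of $D$. The cover is ramified along all three, and all three are inactive. Finally, $\alpha|_{E_Y}$ has no zeros away from the preimages of these three nodes.*

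*Proof.* The inertia group of $E$ fixes $\alpha|_{E_Y}\neq0$, so it is trivial by faithfulness.

The form $(\alpha|_{E_Y})^{\otimes\ell}$ descends to a meromorphic $\ell$-differential on $E\cong\mathbb P^1$, of degree $-2\ell$. Its poles occur only at branch points of $E_Y\to E$ and have order less than $\ell$. So there are at least three branch points. Branch points are nodes of $D$, and $E$ has at most three nodes. Hence $E$ has exactly three neighbours, all with nontrivial inertia. By the first assertion they are inactive.

A zero away from the nodes would have order at least $\ell$. This is impossible, as the total pole order is less than $3\ell$. ∎

Let $D^0$ be the union of the inactive components, and put $D^0_Y=\rho^{-1}(D^0)$. By Lemma 4.1, $\rho$ is étale of degree $\ell$ over $V\setminus D^0$, and $e(V\setminus D^0)=2g+1-r$.

Removing $r$ pairwise nonadjacent trivalent vertices from a tree leaves $2r+1$ connected components. So $D^0$ has $2r+1$ connected components, and each contains a curve with nontrivial inertia. Consequently every connected component of $D_Y^0$ has nontrivial stabilizer in $G$, and the one containing $C$ is $G$-invariant. Thus $b_0(D^0_Y)\le 1+2r\cdot\ell/2$. Since $b_1(D^0_Y)\ge2g$, we get
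$$e(Y)=\ell(2g+1-r)+e(D_Y^0)\le \ell(2g+1)+1-2g+b_2(D^0_Y). \tag{2}$$

Let $Z$ be the union of $D^0_Y$ and the zero set of $\alpha$. Every curve in $Y$ meets $D_Y$, and by Lemma 4.1 the form $\alpha$ has no zeros on $D_Y\setminus D_Y^0$. So each connected component of $Z$ is of one of two kinds:

* it contains a connected component of $D_Y^0$, and has nontrivial stabilizer; or
* it is a single point outside $D_Y$, and has trivial stabilizer.

Let $\nu$ be the number of $G$-orbits of components of the second kind.

**Lemma 4.2.** *$\nu\le2g$.*

*Proof.* Local primitives of $\alpha$ are locally constant on $Z$. So near each connected component $\Gamma$ of $Z$ there is a unique holomorphic function $v$ with $\mathrm dv=\alpha$ and $v|_\Gamma=0$.

Choose a Milnor tube $\mathcal N$ around $\Gamma$. It retracts onto $\Gamma$, and $v$ fibres $\mathcal N^*=\mathcal N\setminus v^{-1}(0)$ over a punctured disc, with fibre $A_\Gamma$. The total index of $\operatorname{Re}\alpha$ in $\mathcal N$ is the Euler characteristic of the pair $(\mathcal N,\{\operatorname{Re}v\le-\varepsilon\})$. Poincaré–Hopf therefore gives the Zeuthen–Segre formula
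$$e(Y)=\sum_\Gamma i_\Gamma,\qquad i_\Gamma=e(\Gamma)-e(A_\Gamma).$$

If $A_\Gamma$ is connected, then $b_1(A_\Gamma)\ge b_1(\Gamma)$. Indeed, $H_1(\mathcal N^*,\mathbb Q)$ surjects onto $H_1(\mathcal N,\mathbb Q)$. It is spanned by $H_1(A_\Gamma,\mathbb Q)$ and one meridian of $v^{-1}(0)$, and the meridian dies in $\mathcal N$. We now distinguish three cases.

*(a) $\Gamma$ is a point.* Then $i_\Gamma$ is a Milnor number, so $i_\Gamma\ge1$.

*(b) $\Gamma$ is a curve and $v^{-1}(0)$ has a branch outside $\Gamma$.* This branch is not in the zero set of $\alpha$, so $v$ vanishes simply along it. Its meridian has winding number one, so $A_\Gamma$ is connected. Also $A_\Gamma$ has nonempty boundary. Hence $i_\Gamma\ge b_2(\Gamma)$.

*(c) $v^{-1}(0)=\Gamma$.* Then $v$ is proper near $\Gamma$. By Stein factorization $v=v_1^k$, where $v_1$ has connected compact fibres $A$. The curves $\rho(A)$ move and miss $C$. If they were rational, we would have $(K_V+C)\cdot\rho(A)<0$, although $K_V+C$ is effective. So $e(A)\le0$. Applying the inequality for $b_1$ to $v_1$, we get
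$$e(A_\Gamma)=k\,e(A)\le e(A)\le 2-b_1(\Gamma).$$
Hence $i_\Gamma\ge b_2(\Gamma)-1$. This is at least $b_2(\Gamma\cap D_Y^0)$ unless $\Gamma\subset D_Y^0$. In that event $\Gamma$ contains $C$, because a fibre is not negative definite. So the exception occurs at most once.

Summing gives $e(Y)\ge\ell\nu+b_2(D_Y^0)-1$. With (2), this yields
$$\ell\nu\le\ell(2g+1)+2-2g<\ell(2g+1).\qquad∎$$

### 4.2. Fixing the critical values

We return to the family $\mathcal Y\to B$ of the surfaces $Y_t$.

**Lemma 4.3.** *There is a closed holomorphic 1-form $\tilde\alpha$ on $\mathcal Y$ that extends $\alpha$ and satisfies $\gamma^*\tilde\alpha=\lambda(\gamma)\tilde\alpha$.*

*Proof.* Extend $[\alpha]$ to a flat family of classes $a_t\in H^1(Y_t,\mathbb C)$. They lie in the $\lambda$-eigenspace, so they restrict to zero on $C_t$.

Every other component of $D_{Y,t}$ is rational or is a cover of $\mathbb P^1$ with at most three branch points. It therefore forms a holomorphically trivial family, and the restriction of $a_t$ to it stays of type $(1,0)$. By $(\dagger)$, applied to the conjugate of the $(0,1)$-part of $a_t$, the class $a_t$ is that of a holomorphic form $\alpha_t$. This form depends holomorphically on $t$.

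For $y\in Y_t$ put $u(y)=\int_{C_t}^y\alpha_t$, starting at any point of $C_t$. The periods do not depend on $t$, so the branches of $u$ on $\mathcal Y$ differ by constants. Take $\tilde\alpha=\mathrm du$. ∎

The set of active components does not depend on $t$, and §4.1 applies to every $\alpha_t$. Shrink $B$ so that the connected components $\Gamma_t$ of $Z_t$ form topologically trivial families with holomorphic sections.

Let $c_\Gamma(t)$ be the value on $\Gamma_t$ of a branch of $u$. Its differential is independent of the branch, and $\mathrm dc_{\gamma\Gamma}=\lambda(\gamma)\,\mathrm dc_\Gamma$. So $c_\Gamma$ is constant whenever $\Gamma$ has nontrivial stabilizer. By Lemma 4.2, the map $t\mapsto(c_\Gamma(t))_\Gamma$ has rank at most $2g$.

Choose a point of $B$ where this rank is maximal and $C_t\notin\Sigma$. By $(\ast)$, the level set through this point contains a disc $B'$ such that:

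* all $c_\Gamma$ are constant on $B'$;
* the Kodaira–Spencer class of $C_t$ along $B'$ is nowhere zero;
* $C_t\in\Sigma$ for at most countably many $t\in B'$.

From now on we work over $B'$. Near $\bigcup_t Z_t$, the form $\tilde\alpha$ has a primitive $v$ that vanishes on $\bigcup_tZ_t$. The function $v^\ell$ is $G$-invariant. It descends to a holomorphic function $\psi$ near $\bigcup_t\rho(Z_t)$.

After shrinking $B'$, blow up sections lying over $\bigcup_t\rho(Z_t)$ until $\{\psi=0\}$ and the active curves together form a relative normal crossing divisor. Call the new fibres $\hat V_t$. Around each point of the total space there are coordinates $(x,y,t)$ in which either

* $\psi=x^ay^b$ with $a>0$ and $b\ge0$; or
* away from the preimage of $\bigcup_t\rho(Z_t)$, the coordinate $x$ is a branch of $u$ up to a constant.

If an active curve passes through the point, we may take it to be $\{y=0\}$. In the first case this holds by the normal crossing condition, and then $b=0$. In the second case it holds by the last assertion of Lemma 4.1.

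Fix $t\in B'$ with $C=C_t\notin\Sigma$, and write $\hat V=\hat V_t$. The form $\alpha_t$ defines a foliation $\mathcal F$ on $\hat V$. By the local description, $\mathcal F$ has reduced singularities and is everywhere transverse to the active curves. The curve $C$ is invariant. So is every curve contracted by $\hat V\to\mathbb P^2$, except for the active ones.

The local vector fields $\partial/\partial t$ in these coordinates are annihilated by $\tilde\alpha$. They are tangent to the family of curves $C_t$ and to the families of active curves. For any active curve $E$, their differences on $\hat V$ are tangent to both $\mathcal F$ and $E$, so they vanish along $E$. They define a class
$$\theta_E\in H^1(\hat V,T_{\mathcal F}(-E)).$$
Its image in $H^1(T_C)$ is the Kodaira–Spencer class of $C_t$ along $B'$. **This image is nonzero.**

### 4.3. Rigidity

Since $C$ is invariant, $\mathcal F$ is not a fibration by rational curves. Take $\sigma$, $\mathcal F_0$, $P_0$ and $N_0$ from (F1), and put $P=\sigma^*P_0$.

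Vector fields tangent to the nodal curve $\sigma(C)$ lift to its normalization $C$. So the map $T_{\mathcal F}\to T_C$ factors through $\sigma^*T_{\mathcal F_0}$.

The resulting map $\sigma^*T_{\mathcal F_0}|_C\to T_C$ vanishes at every point over a singularity of $\mathcal F_0$. If there are $s$ such points, then $\sigma^*K_{\mathcal F_0}\cdot C\ge2g-2+s$. The divisor $N_0$ meets $\sigma(C)$ only at these singularities, and each contributes less than 1 to the intersection number. Hence
$$P\cdot C\ge2g-2>0. \tag{3}$$

**Lemma 4.4.** *We have $P^2=0$, and $P\cdot E=0$ for every active curve $E$.*

*Proof.* Let $E$ be active, and suppose that $P^2>0$ or $P\cdot E>0$. In the first case put $Q=P$. In the second put $Q=P+\varepsilon E$ for a small rational $\varepsilon>0$. In both cases $Q$ is nef and big, and
$$T_{\mathcal F}(-E)\subset\sigma^*T_{\mathcal F_0}(-E)\subset\mathcal O(-\lceil Q\rceil)\subset\mathcal O(-\lceil P\rceil).$$
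By (V), the class $\theta_E$ maps to zero in $H^1(\mathcal O(-\lceil P\rceil))$.

We have $\mathcal O(-\lceil P\rceil)=\sigma^*T_{\mathcal F_0}(\lfloor\sigma^*N_0\rfloor)$. The divisor $\lfloor\sigma^*N_0\rfloor$ is effective, and it is $\sigma$-exceptional because $\lfloor N_0\rfloor=0$. So this sheaf has direct image $T_{\mathcal F_0}$. By the Leray spectral sequence, the map
$$H^1(\sigma^*T_{\mathcal F_0})=H^1(T_{\mathcal F_0})\longrightarrow H^1(\mathcal O(-\lceil P\rceil))$$
is injective. Thus $\theta_E$ maps to zero in $H^1(\sigma^*T_{\mathcal F_0})$, and hence in $H^1(T_C)$. This is a contradiction. ∎

By (3) and Lemma 4.4, (F2) applies. The foliation is not Hilbert modular, because $C$ is invariant and not rational. So there is a fibration $\phi:\hat V\to\mathbb P^1$ whose general fibre $\Phi$ is numerically proportional to $P$. By (3) the invariant curve $C$ is horizontal, so $\mathcal F$ is transverse to $\Phi$.

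Lifting paths along leaves, over a Zariski open subset of $\mathbb P^1$, gives a holonomy group $H\subset\operatorname{Aut}(\Phi)$. The set $C\cap\Phi$ is an orbit of $H$. It has at least three points, since $C$ is not hyperelliptic. So $H$ is finite, and its point stabilizers on $\Phi$ are cyclic.

Let $\tilde R\to\mathbb P^1$ be the associated Galois cover with group $H$. Every horizontal invariant curve is birational to the quotient of $\tilde R$ by one of these cyclic stabilizers. This applies to $C$.

It also applies to some rational curve. Since $\Phi^2=0$, the class of $\Phi$ is not pulled back from $\mathbb P^2$. So some curve $R$ contracted by $\hat V\to\mathbb P^2$ has $R\cdot\Phi>0$. This curve is rational. By Lemma 4.4 it is not active, so it is invariant.

The next lemma now shows that $C\in\Sigma$, contrary to our choice of $t$. This completes the proof of Theorem A.

**Lemma 4.5.** *Let $\tilde R\to\mathbb P^1$ be a connected Galois cover with group $H$, and let $H_1,H_2\subset H$ be cyclic. Suppose that $C=\tilde R/H_1$ has genus $g\ge4$ and that $\tilde R/H_2$ is rational. Then $C\in\Sigma$.*

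*Proof.* Let $C\to\mathbb P^1$ have degree $m$ and $k$ branch points. We may assume $m\ge3$. The monodromy group $\bar H\subset S_m$ is transitive and has cyclic point stabilizers.

Let $1\ne\gamma\in\bar H$ have a fixed point. Assign to each of the $m$ points the unique subgroup of its stabilizer whose order is that of $\gamma$. This assignment is equivariant, so its fibres form a system of blocks. One block is $\operatorname{Fix}(\gamma)$. Hence $|\operatorname{Fix}(\gamma)|$ is a proper divisor of $m$.

So every nontrivial element of $\bar H$ moves at least $m/2$ points. Each branch point therefore contributes at least $m/4$ to the total ramification $2g-2+2m$.

If no local monodromy is a transposition, each branch point contributes at least $\max(2,m/4)$. Then
$$k\le (g-1)+8\le2g+3,$$
so $C\in\Sigma$.

Otherwise $m-2$ divides $m$, so $m\in\{3,4\}$. If $m=4$, there are blocks of size two, and $C$ is a double cover.

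If $m=3$, then $\bar H=S_3$. Let $C'$ be the Galois closure of $C\to\mathbb P^1$, and let $\bar H_2\subset S_3$ be the image of $H_2$. The curve $C'/\bar H_2$ is rational, so it does not dominate $C$. As $\bar H_2$ is cyclic, this forces $\bar H_2=A_3$. The double cover $C'/A_3\to\mathbb P^1$ is then rational, so exactly two local monodromies are transpositions. Riemann–Hurwitz gives $2+2(k-2)=2g+4$. Hence $k=g+3\le 2g+3$. ∎

## 5. Proofs of Theorems B and C

Here the obstruction comes from zero-cycles. We use Mumford's method, in the form given by Bloch and Srinivas [BS].

**Lemma 5.1.** *Let $S$ be a smooth projective variety with $h^0(K_S)\ge2$, and let $W$ be a proper closed subset of $T=S\times S$. For very general $(p,q)\in T$, the cycle $[(p,q)]+[(q,p)]$ is not torsion in $CH_0(T\setminus W)$.*

*Proof.* Let $k\subset\mathbb C$ be a countable algebraically closed field of definition for $S$ and $W$, and let $(p,q)$ be generic over $k$. Suppose the cycle is torsion. The kernel of extension of scalars on Chow groups is torsion, so the cycle is already torsion over $k(T)$.

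Let $\tau$ exchange the two factors of $T$, and let $\Gamma_\tau$ be its graph. Spreading out gives an integer $N>0$ and a relation
$$N(\Delta_T+\Gamma_\tau)=Z_1+Z_2\quad\text{in }CH(T\times T).$$
Here $Z_1$ is supported on $W'\times T$ for a proper closed subset $W'\subset T$, and $Z_2$ is supported on $T\times W$. Both correspondences act as zero on holomorphic forms of top degree. So $\tau^*=-1$ on $H^0(K_T)=H^0(K_S)^{\otimes2}$.

But $\tau^*(\beta_1\otimes\beta_2)=\pm\beta_2\otimes\beta_1$. Taking $\beta_1$ and $\beta_2$ linearly independent gives a contradiction. ∎

**Proof of Theorem B.** Since $H^1(\mathcal O_S)=0$, the group $\operatorname{Pic}S$ is countable. For each $A\in\operatorname{Pic}S$ choose a zero-cycle $z_A$ representing $A^n$, with support $|z_A|$, and put
$$W_A=\Delta_S\cup(|z_A|\times S)\cup(S\times|z_A|).$$
Choose $(p,q)$ so that Lemma 5.1 holds for every $W_A$. Let $\pi:X\to S$ be the blow-up at $p$ and $q$, with exceptional divisors $E_p$ and $E_q$.

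Suppose that $f:X\to\mathbb P^{2n}$ is injective. Then $L=f^*\mathcal O(1)$ is ample, so $L=\pi^*A-aE_p-bE_q$ with $a,b>0$. Thus
$$\pi_*L^n=z_A-a^n[p]-b^n[q].$$

The diagonal of $\mathbb P^{2n}$ has class $\sum_i h^i\times h^{2n-i}$, where $h$ is the hyperplane class. Its pull-back to $X\times X$ is $L^n\times L^n$. By injectivity, this class vanishes on $X\times X\setminus\Delta_X$, so it is represented by a cycle on $\Delta_X$. Pushing forward to $S\times S$ and restricting to the complement of $W_A$ gives
$$a^nb^n\big([(p,q)]+[(q,p)]\big)=0.$$
This contradicts the choice of $(p,q)$. ∎

**Proof of Theorem C.** Let $S$ be smooth and projective of dimension $n$ with $h^0(K_S)\ge2$, and let $S^\circ\subset S$ be a nonempty affine open subset. Put $T^\circ=(S^\circ\times S^\circ)\setminus\Delta$. Choose $(p,q)\in T^\circ$ as in Lemma 5.1, with $W=T\setminus T^\circ$. Let
$$X=\operatorname{Spec}\{h\in\mathbb C[S^\circ]:h(p)=h(q)\}.$$
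This is the irreducible affine variety obtained from $S^\circ$ by identifying $p$ and $q$.

An injection $X\to\mathbb C^{2n}$ gives a map $f:S^\circ\to\mathbb C^{2n}$ such that $f(x)-f(y)$ vanishes on $T^\circ$ exactly at $(p,q)$ and $(q,p)$. By symmetry the two zeros have the same multiplicity $\mu>0$. So $\mu\big([(p,q)]+[(q,p)]\big)$ is the top Chern class of the trivial bundle of rank $2n$ on $T^\circ$, which is zero. This contradicts Lemma 5.1. ∎

For $n=1$, Theorem A also gives smooth affine examples. If $C$ is very general of genus at least 4 and $p\in C$ is any point, then $C\setminus\{p\}$ does not inject into $\mathbb C^2$. Indeed, such a map would extend to an injection $C\to\mathbb P^2$ sending $p$ to the line at infinity.
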